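# A complexity dichotomy for partition functions with mixed signs at every degree bound above three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goldberg, Grohe, Jerrum and Thurley proved that the partition function of a real symmetric matrix is either computable in polynomial time or #P-hard. Cai and Govorov showed that hardness persists under some degree bound, which depends on the matrix.

We fix the degree bound in advance. For every $\Delta\ge4$ and every real symmetric matrix, the partition function on graphs of maximum degree at most $\Delta$ is either computable in polynomial time or #P-hard. The criterion is explicit and decidable in polynomial time, and it changes with every increase of $\Delta$.

For nonnegative matrices we prove that every hard case is already hard at degree three. This settles a conjecture of Dyer and Greenhill from 2000.

## 1 Introduction

Let $A$ be a symmetric $m\times m$ matrix, and let $D$ be a diagonal matrix with positive diagonal entries $D_1,\dots,D_m$. All entries are real algebraic numbers. The *partition function* of a graph $G=(V,E)$ is
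$$Z_{A,D}(G)=\sum_{\xi:V\to[m]}\ \prod_{uv\in E}A_{\xi(u),\xi(v)}\prod_{v\in V}D_{\xi(v)} .$$
The elements of $[m]$ are called *spins*, and we omit $D$ when it is the identity. Let $\mathrm{EVAL}_\Delta(A,D)$ be the problem of computing $Z_{A,D}$ on graphs of maximum degree at most $\Delta$. Loops and parallel edges are allowed, and $\Delta=\infty$ means that there is no bound.

The main theorem of Goldberg, Grohe, Jerrum and Thurley [13] is a dichotomy for $\Delta=\infty$. For $\Delta\le2$ the problem is trivial. This paper treats the values in between.

### Examples

If $A$ is the adjacency matrix of a graph $H$, then $Z_A$ counts $H$-colourings. We shall see that for such matrices no bound $\Delta\geq 3$ makes the problem easier.

Negative entries change this. The $3\times3$ matrix with $2$ on the diagonal and $-1$ elsewhere counts nowhere-zero 3-flows, up to a factor $3^{|V|}$. This is easy for $\Delta=3$: after vertices of degree two are suppressed, a connected cubic graph has two such flows if it is bipartite and none otherwise. On 4-regular graphs these flows are the Eulerian orientations, which are hard to count.

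Hardness can also begin much later. Let $\rho(i)$ be the parity of the number of ones in the binary expansion of $i-1$, and put
$$A^{[k]}_{i,j}=ij\,(-1)^{\rho(i)\rho(j)}\qquad(1\le i,j\le2^k).$$
For $k\geq4$, this matrix becomes hard exactly at degree $k$.

### Complexity

For unbounded degree, dichotomies were proved by Dyer and Greenhill [10] for 0-1 matrices and by Bulatov and Grohe [1] for nonnegative matrices. The real case is in [13], and the complex case is due to Cai, Chen and Lu [3].

Dyer and Greenhill also showed that each hard 0-1 matrix is hard for some finite $\Delta$. Govorov, Cai and Dyer [14] extended this to nonnegative matrices, and Cai and Govorov [4] extended it to complex matrices. In all three results $\Delta$ depends on the matrix, so they do not determine the complexity at a prescribed bound.

Dyer and Greenhill conjectured that $\Delta=3$ always suffices for 0-1 matrices. Even the existence of a universal bound, for 0-1 or for nonnegative matrices, is recorded as open in [14, Section 3].

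### Results and outline of the proofs

Join spins $i$ and $j$ when $A_{i,j}\ne0$. A *component* of $A$ is a connected component of this graph that contains an edge or a loop. If the component is bipartite, let $R$ and $C$ be its two sides. Otherwise let $R=C$ be the whole component. We call $A_{R,C}$ a *block*.

A function $f:\mathbb F_2^k\to\mathbb R$ is *affine* if it vanishes outside some affine subspace and equals $\lambda(-1)^{q}$ on it. Here $\lambda\in\mathbb R$, and $q$ is an $\mathbb F_2$-polynomial of degree at most two.

We call $(A,D)$ **$\Delta$-affine** if every component satisfies the following three conditions.

**(F)** There are surjections $\rho^R:R\to\mathbb F_2^k$ and $\rho^C:C\to\mathbb F_2^k$, equal if $R=C$, a nondegenerate bilinear form $\beta$ on $\mathbb F_2^k$, and nonzero reals $\gamma$ and $\theta_i$ $(i\in R\cup C)$ such that
$$A_{i,j}=\gamma\,\theta_i\theta_j\,(-1)^{\beta(\rho^R(i),\rho^C(j))}\qquad(i\in R,\ j\in C).$$

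Given these data, put $w^R_d(a)=\sum_{i\in R:\,\rho^R(i)=a}D_i\theta_i^d$, and define $w^C_d$ in the same way.

**(E)** For even $d$ with $2\le d\le\Delta$, the functions $w_d^R$ and $w_d^C$ are constant.

**(O)** For odd $d$ with $1\le d\le\Delta$, the functions $w_d^R$ and $w_d^C$ are affine.

**Theorem 1.1 (Dichotomy Theorem).** *Let $4\le\Delta\le\infty$. If $(A,D)$ is $\Delta$-affine, then $\mathrm{EVAL}_\Delta(A,D)$ is computable in polynomial time. Otherwise it is #P-hard, even on simple graphs. Given $A$, $D$ and $\Delta$, one can decide in polynomial time which case holds.*

The case $\Delta=\infty$ is the dichotomy of [13], which our proof does not use.

**Theorem 1.2 (Nonnegative Matrices).** *Let $A$ be nonnegative. If every block has rank one, then $Z_{A,D}$ is computable in polynomial time. Otherwise it is #P-hard on simple graphs of maximum degree three.*

For 0-1 matrices this is the conjecture of Dyer and Greenhill. Theorem 1.1 also tells us at which degree hardness begins.

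**Corollary 1.3.**

1. *For $k\ge4$, $\mathrm{EVAL}_{k-1}(A^{[k]})$ is computable in polynomial time and $\mathrm{EVAL}_k(A^{[k]})$ is #P-hard.*
2. *If $(A,D)$ is not $\infty$-affine, then it is #P-hard at degree $2m^6$. If also no two nonzero rows of $A$ are proportional, then it is #P-hard at degree four.*

We do not classify matrices with mixed signs at $\Delta=3$. Section 5 shows that this case contains the Holant problem of every real symmetric ternary tensor on every finite domain.

The earlier hardness proofs use many parallel edges, which we cannot afford. We instead view $Z_{A,D}$ as a tensor network and build a positive map from a small gadget. If the map has an eigenvalue strictly between $0$ and $1$, interpolation gives the traces of powers of a sum of pair interactions. Our central result, Theorem 2.1, says that these traces are hard for every nontrivial interaction of the form that arises.

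If there is no such eigenvalue, the rows of $A$ lie on linearly independent lines. For nonnegative matrices, a gadget of degree three then forces all blocks to have rank one. For real matrices and $\Delta\ge4$, we can then simulate vertices of any even degree, and orthogonality tests yield (F), (E) and (O).

### Preliminaries

We write $\le$ for polynomial-time Turing reducibility. Each reduction works in a fixed real number field. In the decision statement, the entries are given by rational coordinates in a common, explicitly presented real number field. Our only source of hardness is the problem of counting independent sets in a connected simple graph [19].

Let $\mathcal F$ be a finite set of tensors on $\mathbb R^r$. A *network* over $\mathcal F$ is a multigraph whose vertices carry tensors from $\mathcal F$, with one leg for each incident edge-end. Its *value* is the sum, over all assignments of indices in $[r]$ to the edges, of the product of the selected tensor entries. The value is invariant under orthogonal changes of basis. The problem of computing it is $\mathrm{Holant}(\mathcal F)$.

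A *gadget* is a network with dangling edges, and it realises a tensor. We say that $f$ *can be added* to $\mathcal F$ if $\mathrm{Holant}(\mathcal F\cup\{f\})\le\mathrm{Holant}(\mathcal F)$. This holds for every tensor realised by a gadget.

Finally, $\tau$ denotes the trace divided by the dimension.

## 2 Pair interactions

Fix finitely many families of matrices, indexed by $c$. Family $c$ consists of real algebraic symmetric $r_c\times r_c$ matrices $Y_{c,1},\dots,Y_{c,n_c}$. For a simple bipartite graph $X$, define an operator on $(\mathbb R^{r_c})^{\otimes V(X)}$ by
$$H_{c,X}=\sum_{uv\in E(X)}\sum_{\alpha=1}^{n_c}Y_{c,\alpha}^{(u)}Y_{c,\alpha}^{(v)} .$$
The superscript names the tensor factor on which a matrix acts. The problem $\mathrm{MOM}$ takes $X$ and an integer $L\ge1$ in unary, and asks for
$$m_L(X)=\sum_c\tau\big(H_{c,X}^{L}\big).$$

**Theorem 2.1.** *If some $Y_{c,\alpha}$ is not a multiple of the identity, then $\mathrm{MOM}$ is #P-hard.*

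We derive the theorem from two lemmas, whose full proofs are in Section 7.

**Cumulants.** Put $Y_c(x)=\sum_\alpha x_\alpha Y_{c,\alpha}$. Define multilinear forms $\kappa_{c,j}$ on $\mathbb R^{n_c}$ recursively by
$$\tau\big(Y_c(x_1)\cdots Y_c(x_j)\big)=\sum_{\pi}\prod_{B\in\pi}\kappa_{c,|B|}(x_B).\tag{2.1}$$
Here $\pi$ ranges over the partitions of $[j]$, and $x_B$ lists the $x_\ell$ with $\ell\in B$ in increasing order of $\ell$.

In particular, $\kappa_{c,j}(x,\dots,x)$ is the ordinary $j$th cumulant of a uniformly chosen eigenvalue of $Y_c(x)$. The matrix $\Sigma_c$ of $\kappa_{c,2}$ is symmetric and positive semidefinite. Its kernel consists of the $x$ for which $Y_c(x)$ is scalar.

Let $K_{c,d}$ be the symmetrisation of the tensor
$$(x_1,\dots,x_d)\mapsto\kappa_{c,d}(\Sigma_c^{1/2}x_1,\dots,\Sigma_c^{1/2}x_d).$$
For a $d$-regular multigraph $\Gamma$, let $W_c(\Gamma)$ be the value of the network with $K_{c,d}$ at every vertex. Put $W(\Gamma)=\sum_cW_c(\Gamma)$.

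**Labellings.** A *labelling system* $\mathcal L$ on $\Gamma$ gives each vertex and each edge a nonempty finite set of labels. For each incident vertex–edge pair, it specifies which pairs of labels are compatible. Let $\mathrm{sol}(\mathcal L)$ be the number of labellings that are compatible at every incidence.

**Lemma 2.2 (Covering Lemma).** *Fix $d\ge3$. Given a connected loopless $d$-regular multigraph $\Gamma$ and a labelling system $\mathcal L$, one can compute $W(\Gamma)\,\mathrm{sol}(\mathcal L)$ in polynomial time with an oracle for $\mathrm{MOM}$.*

*Proof sketch.* By (2.1), $m_L(X)$ is a linear combination of homomorphism counts into $X$. Interpolation lets us put signs on the vertices of $X$. We choose them so that only copies of the subdivision of $\Gamma$ survive.

**The graphs $\Gamma_s(G)$.** A *link* consists of two vertices, its *entry* and its *exit*, joined by $d-2$ parallel edges. Let $G$ be a connected simple graph with edges $e_1,\dots,e_\ell$, where $\ell\ge1$. Form a sequence of $2\ell s$ links. It starts with $s$ links of type $e_1$, then $s$ of type $e_2$, and so on up to $e_\ell$. It continues with the same types in reverse order.

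For each $u\in V(G)$, take the links whose type contains $u$, in cyclic order. Join the exit of each to the entry of the next by an edge, called a *$u$-edge*. The resulting multigraph $\Gamma_s(G)$ is connected, loopless and $d$-regular.

**Lemma 2.3 (Non-Vanishing Lemma).** *Under the hypothesis of Theorem 2.1, there are $d\ge3$ and a polynomial $p$ with the following property. For every $G$ as above, $W(\Gamma_s(G))>0$ for some $s$ with $1\le s\le p(\ell)$.*

*Proof sketch.* Each $W_c(\Gamma_s(G))$ is a squared norm. For suitable $c$ and $d$, the range of a link contains a tensor $z\otimes z\neq0$, and this prevents the norm from vanishing for all $s$.

*Proof of Theorem 2.1.* Take $d$ from Lemma 2.3. With one-element label sets and all pairs compatible, Lemma 2.2 computes $W(\Gamma_s(G))$. So we can find an $s$ for which this number is nonzero.

Now define $\mathcal L$ on $\Gamma_s(G)$. The vertices and internal edges of a link of type $uv$ are labelled by the maps $\{u,v\}\to\{0,1\}$ that are not identically $1$. A $u$-edge is labelled by $0$ or $1$. A vertex is compatible with an internal edge if their labels are equal. It is compatible with a $u$-edge if the value of its label at $u$ is the label of that edge.

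In a compatible labelling, all links whose type contains $u$ give $u$ the same value. Hence $\mathrm{sol}(\mathcal L)$ is the number of independent sets of $G$. We obtain it from Lemma 2.2 by one division. ∎

## 3 The General Case

Spins with zero rows matter only for isolated vertices, so we assume that $A$ has no zero row. Let $r=\operatorname{rank}A$. Write $D^{1/2}AD^{1/2}=U\Lambda U^T$, where $U^TU=I_r$ and $\Lambda$ is diagonal and invertible. Let $v_i\ne0$ be the $i$th row of $D^{-1/2}U$, written as a column. Then
$$A_{i,j}=v_i^T\Lambda v_j,\qquad\sum_iD_iv_iv_i^T=I.\tag{3.1}$$

Put $T_d=\sum_iD_iv_i^{\otimes d}$, so that $T_2=I$. For finite $\Delta$, let $\mathcal T_\Delta=\{T_1,\dots,T_\Delta,\Lambda\}$. If $G$ has no isolated vertex, then $Z_{A,D}(G)$ is the value of the network with $T_{\deg v}$ at each vertex $v$ and $\Lambda$ on each edge.

The following four lemmas are proved in Section 8.

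**Lemma 3.1 (Network Lemma).** *For $2\le\Delta<\infty$, $\mathrm{Holant}(\mathcal T_\Delta)$ reduces to $\mathrm{EVAL}_\Delta(A,D)$ on simple graphs.*

Write $Q_i=v_iv_i^T$. For an $m\times m$ matrix $M$, define a tensor with four legs and a corresponding linear map on matrices:
$$\Theta_M=\sum_{i,j}M_{i,j}\,Q_i\otimes Q_j,\qquad\Phi(S)=\sum_{i,j}M_{i,j}\operatorname{tr}(Q_jS)\,Q_i .$$

**Lemma 3.2 (Positive Gadget Lemma).** *Let $M$ be symmetric and positive semidefinite, with nonnegative algebraic entries and positive diagonal. At least one of the following holds.*

**Outcome 1.** *$\mathrm{Holant}(\Theta_M)$ is #P-hard.*

**Outcome 2.** *The spins can be partitioned into classes $c$ such that:*

- *$M_{i,j}=0$ whenever $i$ and $j$ are in different classes;*
- *the spaces $V_c=\operatorname{span}\{v_i:i\in c\}$ are pairwise orthogonal;*
- *$\Phi$ has rank one on each space $\mathcal S_c$ of symmetric matrices with range in $V_c$.*

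**Lemma 3.3 (Structure Lemma).** *Let $4\le\Delta<\infty$. Suppose that every $v_i$ is a multiple of a member of one orthonormal basis. Then $\mathrm{Holant}(\mathcal T_\Delta)$ is #P-hard or $(A,D)$ is $\Delta$-affine.*

**Lemma 3.4 (Algorithm Lemma).**

1. *For every $\Delta\le\infty$, if $(A,D)$ is $\Delta$-affine then $\mathrm{EVAL}_\Delta(A,D)$ is computable in polynomial time.*
2. *Conditions (E) and (O) do not depend on the data chosen in (F). A $2m^6$-affine pair is $\infty$-affine. Whether $(A,D)$ is $\Delta$-affine can be decided in polynomial time.*

The proof of Lemma 3.3 uses Theorem 1.2, which we therefore prove first.

*Proof of Theorem 1.2.* If all blocks have rank one, then $(A,D)$ is $\infty$-affine with $k=0$, and Lemma 3.4 applies.

For hardness, join two copies of $T_3$ by a path carrying $\Lambda^2$. This realises $\Theta_M$ with
$$M_{i,j}=D_iD_j\langle\Lambda v_i,\Lambda v_j\rangle=D_iD_j(ADA)_{i,j}.$$
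This matrix meets the hypotheses of Lemma 3.2. By Lemma 3.1, it suffices to show that Outcome 2 forces all blocks to have rank one.

Put $\psi(S)=\sum_iD_i(v_i^TSv_i)v_i$. Then $\operatorname{tr}(S\Phi(S))=\|\Lambda\psi(S)\|^2$. Since $\Phi$ is positive semidefinite for the trace inner product, $\Phi$ and $\psi$ have the same kernel on $\mathcal S_c$.

We claim that $\psi(\mathcal S_c)=V_c$. Let $u$ be the orthogonal projection of $\Lambda\sum_jv_j$ onto $V_c$. For $i\in c$ we have $\langle v_i,u\rangle=\sum_jA_{i,j}>0$. If $y\in V_c$ is orthogonal to $\psi(\mathcal S_c)$, then
$$0=\langle y,\psi(yu^T+uy^T)\rangle=2\sum_{i\in c}D_i\langle v_i,y\rangle^2\langle v_i,u\rangle .$$
Hence $y=0$, which proves the claim.

In Outcome 2, therefore, every $V_c$ is a line. If rows $i$ and $j$ of $A$ are both nonzero in some column, then $M_{i,j}>0$. So $i$ and $j$ lie in one class, and the two rows are proportional. Any two rows of a block are linked by a chain of such pairs. ∎

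*Proof of Theorem 1.1.* Tractability and decidability are given by Lemma 3.4. For hardness, that lemma also lets us assume that $\Delta$ is finite.

Apply Lemma 3.2 with $M=D$, for which $\Theta_M=T_4$. Here $\Phi(\mathcal S_c)$ is the span of the $Q_i$ with $i\in c$. So in Outcome 2 the vectors in each class are proportional, and Lemma 3.3 applies. It follows that $\mathrm{Holant}(\mathcal T_\Delta)$ is #P-hard unless $(A,D)$ is $\Delta$-affine. Lemma 3.1 completes the proof. ∎

*Proof of Corollary 1.3.* The matrix $A^{[k]}$ satisfies (F) over $\mathbb F_2$ with $\theta_i=i$, and
$$\sum_{d\ge0}\big(w_d(0)-w_d(1)\big)\frac{z^d}{d!}=e^z\prod_{j=0}^{k-1}\big(1-e^{2^jz}\big).$$
The right side vanishes to order exactly $k$ at $z=0$. (This is Prouhet's classical identity for power sums.) Thus $w_d$ is constant for $d<k$. The function $w_k$ takes two distinct positive values, so it is neither constant nor affine. Part 1 follows from Lemma 3.4 and Theorem 1.1.

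The first assertion of part 2 follows from the same two results. For the second, suppose that $(A,D)$ is 4-affine and has no proportional nonzero rows. Then $\rho^R$ and $\rho^C$ are injective. Condition (E) for $d=2,4$ makes $|\theta_i|$ and $D_i$ constant on each side. So every $w_d$ is a multiple of $w_1$ or of $w_2$, according to the parity of $d$, and $(A,D)$ is $\infty$-affine. ∎

## 4 Outline of the paper

Section 5 identifies the ideas taken from earlier work and discusses the case left open. Section 6 collects two tools. Sections 7 and 8 prove the lemmas of Sections 2 and 3.

## 5 Related Work

Fixed degree bounds have been classified in more restricted settings, including list homomorphisms [15] and two spins on regular graphs [5]. Xia [20] showed that no universal degree bound exists for complex matrices. Our theorems do not cover complex entries, for which [4] remains the reference. Recent work of Liu and Meng [17] classifies nonnegative matrices under a different restriction, planarity.

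Several parts of our proof adapt known ideas.

- Interpolation by stretching comes from [10]. Merging proportional rows into spins with degree-dependent weights is done in [14].
- The Covering Lemma follows the method of isolating one term in a linear combination of homomorphism counts, due to Curticapean, Dell and Marx [9]. It is closest to Curticapean's polynomial-time version [8], which combines a cardinality filter with a colour-surjectivity filter. We use signed vertices where he uses Cai–Fürer–Immerman graphs.
- In Lemma 3.2 we make a positive map unital in the standard way, and we extract a sum of interactions from a product as in the Lie–Trotter formula.
- The tests in Lemma 3.3 are a form of the block orthogonality of Cai and Chen [2]. They recover the group, linearity and degree conditions of [13].

The new ingredients are Theorem 2.1 and its use in Lemma 3.2.

It remains open whether a dichotomy holds for mixed signs at $\Delta=3$. To see what this would involve, let $f$ be any real algebraic symmetric tensor of order three, and write $f=\sum_jx_j^{\otimes3}$. The vectors $2x_j,-x_j,-x_j$, taken over all $j$, sum to zero, and their tensor cubes sum to $6f$. Add pairs $\pm y$ so that the tensor squares sum to $\lambda I$ for some $\lambda>0$. Let $A$ be the Gram matrix of the resulting list.

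In $Z_A$, a vertex of degree one gives the value zero. A vertex of degree two can be suppressed at the cost of a factor $\lambda$, and a vertex of degree three carries $6f$. So $\mathrm{EVAL}_3(A)$ is equivalent to $\mathrm{Holant}(f)$. We know of no classification of these problems on arbitrary domains. See [16] for domain size four with all unary tensors available.

## 6 Technical Tools

### 6.1 Interpolation

Let $b_1,\dots,b_N$ be distinct positive numbers. By Vandermonde's determinant, the coefficients of $\sum_j\eta_jb_j^s$ are determined by its values at $N$ consecutive integers $s$.

In our reductions, each $b_j$ is a product of polynomially many factors from a fixed finite set of algebraic numbers. Then $N$ is polynomially bounded, and the coefficients can be found in polynomial time.

**Lemma 6.1 (Interpolation Lemma).** *Let $f_s=\sum_{j=1}^k\mu_j^sg_j$, where the $g_j$ are algebraic tensors and $\mu_1>\dots>\mu_k>0$ are algebraic. Suppose that for each integer $s\ge1$ a gadget over $\mathcal F$ realising $f_s$ can be built in time polynomial in $s$. Then $g_1$ can be added to $\mathcal F$, and so can $f_t$ for any fixed rational $t$. In particular, rational powers of a realisable positive definite matrix can be added.*

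*Proof.* Given a network with $n$ occurrences of the new tensor, replace each of them by $f_s$. The value becomes $\sum_b\eta_bb^s$, where $b$ ranges over the products of $n$ of the $\mu_j$. Compute the $\eta_b$. The value for $f_t$ is $\sum_b\eta_bb^t$. The value for $g_1$ is the coefficient belonging to $b=\mu_1^n$. For the last assertion, use paths and the spectral decomposition. ∎

### 6.2 Affine functions

For $f:\mathbb F_2^k\to\mathbb R$ and $p,a\in\mathbb F_2^k$, put $f_{p,a}(y)=(-1)^{a\cdot y}f(y+p)$. The next lemma is a real form of a familiar characterisation of stabiliser states.

**Lemma 6.2.** *The function $f$ is affine if and only if $\langle f,f_{p,a}\rangle\in\{0,\pm\|f\|^2\}$ for all $p$ and $a$.*

*Proof.* Suppose that $f$ is affine. Then $f(y)f(y+p)$ either vanishes identically or is $\pm\lambda^2$ times a character on the support of $f$. This gives the condition.

Conversely, assume the condition, and let $p$ be a difference of two points of the support. The function $y\mapsto f(y)f(y+p)$ is nonzero, so one of its Fourier coefficients $\langle f,f_{p,a}\rangle$ is nonzero. By the equality case of Cauchy–Schwarz, $f_{p,a}=\pm f$.

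The support is therefore invariant under all its differences, so it is an affine subspace. Also $|f|$ is constant on it. Write the sign of $f$ as $(-1)^q$. Each derivative $q(y+p)+q(y)$ along the subspace has degree at most one, so $q$ has degree at most two. ∎

## 7 The Proofs for Section 2

### 7.1 The Covering Lemma

*Proof of Lemma 2.2.* The proof has three parts.

**Part 1: Expanding the moments.** Let $X$ have sides $U$ and $U'$. For partitions $\pi,\pi'$ of $[L]$, let $F_{\pi,\pi'}$ be the following bipartite multigraph. Its left vertices are the parts of $\pi$, and its right vertices are the parts of $\pi'$. For each $\ell\in[L]$, it has an edge joining the two parts that contain $\ell$. Put
$$\omega(\pi,\pi')=\sum_c\ \sum_{\alpha\in[n_c]^L}\ \prod_{B\in\pi}\kappa_{c,|B|}(\alpha_B)\prod_{B'\in\pi'}\kappa_{c,|B'|}(\alpha_{B'}),$$
where indices stand for the corresponding unit vectors. We claim that
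$$m_L(X)=\sum_{\pi,\pi'}\omega(\pi,\pi')\hom(F_{\pi,\pi'},X),\tag{7.1}$$
where homomorphisms are required to respect the sides.

A term of $H_{c,X}^L$ is given by $\alpha\in[n_c]^L$ and by maps $f:[L]\to U$ and $f':[L]\to U'$ such that $f(\ell)f'(\ell)\in E(X)$ for all $\ell$. Its normalised trace factorises over the vertices of $X$. Apply (2.1) to each factor. This produces a sum over the pairs $\pi,\pi'$ on whose parts $f$ and $f'$, respectively, are constant. For fixed $\pi,\pi'$, such pairs $(f,f')$ are exactly the homomorphisms from $F_{\pi,\pi'}$ to $X$. This proves (7.1).

**Part 2: Introducing signs.** Give each vertex $x$ of $X$ a sign $\varepsilon(x)$. Replace each positive vertex by $p$ twins and each negative vertex by $q$ twins. By (7.1), the resulting moment is a polynomial in $p$ and $q$ of degree at most $2L$. We determine it by oracle calls with $1\le p,q\le2L+1$.

Substitute $(p,q)=(y,-y)$ and take the coefficient of $y^t$. This computes
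$$\sum_{|\pi|+|\pi'|=t}\omega(\pi,\pi')\sum_{\varphi:F_{\pi,\pi'}\to X}\ \prod_{B\in V(F_{\pi,\pi'})}\varepsilon(\varphi(B)).\tag{7.2}$$

**Part 3: Choosing $X$.** Let $\Gamma^\circ$ be the incidence graph of $\Gamma$, with $V(\Gamma)$ on the left and $E(\Gamma)$ on the right. It is simple and connected. Set
$$L=|E(\Gamma^\circ)|,\qquad t=|V(\Gamma^\circ)|=L/d+L/2.$$

The vertices of $X$ are the triples $(z,a,S)$, where $z\in V(\Gamma^\circ)$, $a$ is a label of $z$, and $S$ is a subset of the neighbourhood $N(z)$. Such a vertex has sign $(-1)^{|N(z)|-|S|}$. Join $(z,a,S)$ to $(z',a',S')$ if $z'\in S$, $z\in S'$, and $a,a'$ are compatible. Since $d$ is fixed, $X$ has polynomial size.

A homomorphism from $F=F_{\pi,\pi'}$ to $X$ consists of:

- a homomorphism $g:F\to\Gamma^\circ$;
- a label of $g(B)$ for each vertex $B$, with these labels compatible along every edge of $F$;
- for each $B$, a set $S_B$ with $g(N(B))\subseteq S_B\subseteq N(g(B))$.

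The signed sum over $S_B$ is $1$ if $g(N(B))=N(g(B))$, and it is $0$ otherwise. So only maps $g$ that are surjective on every neighbourhood contribute to (7.2).

The image of such a map is closed under taking neighbours, so $g$ is onto both the vertices and the edges of $\Gamma^\circ$. Both graphs have $t$ vertices and $L$ edges. Hence $g$ is an isomorphism, and the labels can be chosen in $\mathrm{sol}(\mathcal L)$ ways.

The contributing triples $(\pi,\pi',g)$ thus correspond to the $L!$ orderings of $E(\Gamma^\circ)$. For each ordering, $\omega(\pi,\pi')$ is the sum over $c$ of the value of a network on $\Gamma^\circ$. This network has $\kappa_{c,d}$ at each left vertex, with its legs in the induced order, and $\Sigma_c$ at each right vertex.

Distinct left vertices have disjoint sets of incident edges. A uniformly random ordering therefore induces independent uniform orders at these vertices, and averaging symmetrises each $\kappa_{c,d}$. Splitting each $\Sigma_c$ into two square roots shows that (7.2) equals $L!\,W(\Gamma)\,\mathrm{sol}(\mathcal L)$. ∎

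### 7.2 The Non-Vanishing Lemma

We use the following classical theorem of Macaulay. *If a set of quadratic forms in $n$ variables has no common zero in $\mathbb C^n\setminus\{0\}$, then the ideal it generates contains every form of degree greater than $n$.* Indeed, $n$ generic linear combinations of the forms are a regular sequence, whose quotient ring has Hilbert series $(1+t)^n$. See [12] for these facts about regular sequences.

*Proof of Lemma 2.3.* Choose $c$ and $x$ such that $Y=Y_c(x)$ is not scalar, and put $n=n_c$.

**Claim 1.** *There is a $d>\max(n,2)$ with $K_{c,d}\ne0$.*

The Taylor coefficients of $h(z)=\log\tau(e^{zY})$ are $\kappa_{c,j}(x,\dots,x)/j!$. Suppose that only finitely many are nonzero. Since $h$ is real analytic on $\mathbb R$, it is then a polynomial. The bound $|h(z)|\le\|Y\|\,|z|$ makes its degree at most one. But $h''(0)>0$ because $Y$ is not scalar, a contradiction.

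So $\kappa_{c,d}(x,\dots,x)\ne0$ for some $d>\max(n,2)$. Adding an element of $\ker\Sigma_c$ to $x$ only shifts the eigenvalues of $Y$, which leaves this cumulant unchanged. We may therefore assume that $x=\Sigma_c^{1/2}x'$. Then $K_{c,d}(x',\dots,x')\ne0$. ⊣

Regard $K=K_{c,d}$ as a map from $(\mathbb R^n)^{\otimes(d-2)}$ to $\mathbb R^n\otimes\mathbb R^n$. A link realises the positive semidefinite operator $M=KK^T$. Let $\Pi$ be the orthogonal projection onto its range. This is also the range of $K$, and it consists of symmetric tensors.

**Claim 2.** *There is a nonzero $z\in\mathbb C^n$ with $\Pi(z\otimes z)=z\otimes z$.*

Identify forms with symmetric tensors. If a quadratic form $q$ is orthogonal to the range of $K$, then $\langle K,qg\rangle=0$ for every form $g$ of degree $d-2$. If these $q$ had no common nonzero complex root, Macaulay's theorem would give $K=0$. So they have such a root $z$. Then $z\otimes z$ lies in the complexified range of $K$. ⊣

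On $(\mathbb R^n)^{\otimes V(G)}$, put $P_s=M_{e_1}^s\cdots M_{e_\ell}^s$, where $M_e$ acts on the two factors belonging to $e$. By the construction of $\Gamma_s(G)$,
$$W_c(\Gamma_s(G))=\operatorname{tr}(P_sP_s^T)\ge0.$$
The same argument shows that the contribution of every other family is nonnegative.

For $s\geq1$, the displayed trace has the form $\sum_b\eta_bb^s$, where $b$ ranges over the products of $2\ell$ positive eigenvalues of $M$. There are at most $p(\ell)=(2\ell+1)^{n^2}$ such products. Moreover,
$$\sum_b\eta_b=\operatorname{tr}(P_0P_0^T),\qquad\text{where }P_0=\Pi_{e_1}\cdots\Pi_{e_\ell}.$$
By Claim 2, $P_0$ fixes $z^{\otimes V(G)}$, so $\sum_b\eta_b>0$. Hence the trace cannot vanish for all $s=1,\dots,p(\ell)$. ∎

## 8 The Proofs for Section 3

### 8.1 The Network Lemma

*Proof of Lemma 3.1.* Cycles consisting only of copies of $\Lambda$ contribute known factors. The rest of the network is a multigraph of maximum degree at most $\Delta$, with tensors $T_d$ at its vertices and a power $\Lambda^{k_e}$, $k_e\ge0$, on each edge $e$.

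For $s\ge2$, replace $e$ by a path of $k_e+2s$ edges. This gives a simple graph $G_s$ of maximum degree at most $\Delta$. Since $T_2=I$, the number $Z_{A,D}(G_s)$ is the value of the network with $\Lambda^{k_e+2s}$ on $e$. It has the form $\sum_b\eta_bb^s$, where each $b$ is a product of eigenvalues of $\Lambda^2$. These are positive, so interpolation gives the value at $s=0$. ∎

### 8.2 The Positive Gadget Lemma

*Proof of Lemma 3.2.* Joining the last two legs of $\Theta_M$ realises
$$N=\Phi(I)=\sum_i\Big(\sum_jM_{i,j}\|v_j\|^2\Big)Q_i .$$
This matrix is positive definite, so we can add $N^{-1/2}$. Put $J_{i,j}=(v_i^TN^{-1/2}v_j)^2$. Join spins $i$ and $j$ if $M_{i,j}>0$ or $J_{i,j}>0$, and take the connected components as the classes.

**Claim 1.** *The spaces $V_c$ are pairwise orthogonal.*

They are orthogonal for the positive definite form $N^{-1/2}$, so their sum is direct. By (3.1), $v_i=\sum_jD_j\langle v_j,v_i\rangle v_j$. If $i\notin c$, the part of this sum with $j\in c$ must vanish. Taking its inner product with $v_i$ gives $\sum_{j\in c}D_j\langle v_j,v_i\rangle^2=0$. ⊣

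Let $P_c$ be the orthogonal projection onto $V_c$, and let $r_c=\dim V_c$. Then $\Phi(P_c)=NP_c=P_cN$. Define
$$\Psi(S)=N^{-1/2}\Phi(S)N^{-1/2},\qquad\langle S,S'\rangle_N=\operatorname{tr}(SN^{1/2}S'N^{1/2}).$$
The map $\Psi$ preserves each $\mathcal S_c$ and fixes $P_c$. It depends only on the symmetric parts of the diagonal blocks $P_cSP_c$. On symmetric matrices,
$$\langle S,\Psi(S')\rangle_N=\sum_{i,j}M_{i,j}\operatorname{tr}(Q_iS)\operatorname{tr}(Q_jS').$$
So $\Psi$ is self-adjoint and positive semidefinite for the inner product $\langle\cdot,\cdot\rangle_N$.

**Claim 2.** *On $\mathcal S_c$, the eigenvalue $1$ of $\Psi$ is simple, and all other eigenvalues lie in $[0,1)$.*

Let $\Psi(S)=\mu S$ with $0\ne S\in\mathcal S_c$ and $\mu\ge1$. For $i\in c$, put $x_i=v_i^TSv_i/\|v_i\|^2$. We have $x\ne0$, since otherwise $\Phi(S)=0$. Evaluating $v_i^T\Psi(S)v_i$ gives $\mu x=\Xi x$, where
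$$\Xi_{i,k}=\frac{\|v_k\|^2}{\|v_i\|^2}\sum_jJ_{i,j}M_{j,k}\qquad(i,k\in c).$$
The case $S=P_c$ shows that $\Xi$ is stochastic. Both $J$ and $M$ have positive diagonals, so $\Xi_{i,k}>0$ whenever $M_{i,k}>0$ or $J_{i,k}>0$. Thus $\Xi$ is irreducible.

By the Perron–Frobenius theorem, $\mu=1$ and $x$ is constant. Then $\Phi(S)$ is a multiple of $\Phi(P_c)$, so $S=\Psi(S)$ is a multiple of $P_c$. ⊣

Suppose that Outcome 2 fails for these classes. Then $\Psi$ has an eigenvalue in $(0,1)$ on some $\mathcal S_c$. We shall reduce a hard case of $\mathrm{MOM}$ to $\mathrm{Holant}(\Theta_M)$.

**Normalising the gadget.** Put $\nu_c=\langle P_c,P_c\rangle_N$. Extend $P_c/\sqrt{\nu_c}$ to an algebraic eigenbasis of $\mathcal S_c$, orthonormal for $\langle\cdot,\cdot\rangle_N$. Let $S_\alpha$ $(\alpha\in\mathcal A_c)$ be those of its members whose eigenvalues $\mu_\alpha$ lie in $(0,1)$.

A chain of $s$ copies of $\Theta_M$, with $N^{-1/2}$ on every connecting and outer leg, realises the map $S\mapsto\Psi^s(N^{-1/2}SN^{-1/2})$. We have $\langle S_\alpha,N^{-1/2}SN^{-1/2}\rangle_N=\operatorname{tr}(S_\alpha S)$, and likewise for $P_c$. So the tensor of this chain is
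$$\sum_c\Big(\nu_c^{-1}P_c\otimes P_c+\sum_{\alpha\in\mathcal A_c}\mu_\alpha^s\,S_\alpha\otimes S_\alpha\Big).$$

By Lemma 6.1 we can add its leading term $\sum_c\nu_c^{-1}P_c\otimes P_c$. Joining a leg of the first factor to a leg of the second gives $\sum_c\nu_c^{-1}P_c$. Add the inverse of this matrix, and attach it to one leg of the chain and to one leg of the leading term. With $Y_\alpha=\sqrt{\nu_c}\,S_\alpha$ for $\alpha\in\mathcal A_c$, we obtain
$$\Omega_s=\sum_c\Big(P_c\otimes P_c+\sum_{\alpha\in\mathcal A_c}\mu_\alpha^s\,Y_\alpha\otimes Y_\alpha\Big),\qquad\Omega_\infty=\sum_cP_c\otimes P_c .$$
The gadget for $\Omega_s$ has size $O(s)$. A partial trace of $\Omega_\infty$ is $\sum_cr_cP_c$, so we can also add $\sum_cr_c^{-1}P_c$.

**Extracting the moments.** Let $\mu$ be the largest of the $\mu_\alpha$ over all classes. Let family $c$ consist of the restrictions to $V_c$ of those $Y_\alpha$ with $\alpha\in\mathcal A_c$ and $\mu_\alpha=\mu$. Some family is nonempty. Its members are not scalar, since they are nonzero and $\langle\cdot,\cdot\rangle_N$-orthogonal to $P_c$.

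Given an instance $(X,L)$ of $\mathrm{MOM}$ in which $X$ has an edge, take one wire for each vertex of $X$. View $\Omega_s$ and $\Omega_\infty$ as operators on two wires. For $j\ge0$, build a network as follows.

1. Apply $\Omega_\infty$ to consecutive wires in some linear order. This confines all wires to a common $V_c$.
2. Repeat $j$ times: apply $\Omega_s$ to each edge of $X$, in a fixed order.
3. Apply $\sum_cr_c^{-1}P_c$ to every wire, and close each wire into a cycle.

The value of this network is $\sum_c\tau(O_{c,s}^j)$, where $O_{c,s}$ is the following operator on $V_c^{\otimes V(X)}$:
$$O_{c,s}=\prod_{uv\in E(X)}\Big(I+\sum_{\alpha\in\mathcal A_c}\mu_\alpha^s\,Y_\alpha^{(u)}Y_\alpha^{(v)}\Big).$$
From the values for $j=0,\dots,L$, the binomial theorem gives $\sum_c\tau\big((O_{c,s}-I)^L\big)$.

As a function of $s$, this has the form $\sum_b\eta_bb^s$, where $b$ ranges over products of at most $L|E(X)|$ of the $\mu_\alpha$. Every term of $O_{c,s}-I$ has base at most $\mu$. Since all $\mu_\alpha<1$, equality holds only for terms that use a single edge and have $\mu_\alpha=\mu$. These terms sum to $\mu^sH_{c,X}$.

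Hence the coefficient belonging to $b=\mu^L$ is $m_L(X)$. Interpolation recovers it, and Theorem 2.1 gives Outcome 1. ∎

### 8.3 The Structure Lemma

*Proof of Lemma 3.3.* Write $v_i=\theta_ie_{\rho(i)}$, where $e_1,\dots,e_r$ is the orthonormal basis. The map $\rho:[m]\to[r]$ is onto. In this basis $\Lambda$ is a nonsingular symmetric matrix $B$, and
$$A_{i,j}=\theta_i\theta_jB_{\rho(i),\rho(j)},\qquad T_d=\sum_aw_d(a)\,e_a^{\otimes d},\qquad w_d(a)=\sum_{\rho(i)=a}D_i\theta_i^d .$$
Joining two legs of $T_4$ gives the positive definite matrix $\operatorname{diag}(w_4)$. After adding its inverse, we can realise the equality tensor $\sum_ae_a^{\otimes4}$. Trees of this tensor give equality tensors of every even order.

A *marked graph* carries at each vertex a multiset of marks from $[\Delta]$. The weight of an assignment $\sigma:V\to[r]$ is a product. It has a factor $B_{\sigma(u),\sigma(v)}$ for each edge $uv$, and a factor $w_d(\sigma(v))$ for each mark $d$ at $v$. Call a vertex *even* if its degree plus the sum of its marks is even.

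If all vertices are even, the total weight is the value of a network available to us. Put an equality tensor at each vertex, put $B$ on each edge, and for each mark $d$ attach all legs of a copy of $T_d$.

A *test* is a marked graph with two disjoint lists of external vertices, in which all other vertices are even. Its matrix $F$ has as entry $F(x,y)$ the total weight of the assignments that give the two lists the values $x$ and $y$.

**Claim 1.** *If a test matrix has two rows that are neither linearly dependent nor orthogonal, then $\mathrm{Holant}(\mathcal T_\Delta)$ is #P-hard.*

Glue two copies of the test along the second list, obtaining $FF^T$. Two parallel copies of the result give the entrywise square $F'$ of $FF^T$. In this last marked graph every vertex is even. Substituting it for the edges of an input graph, with a tuple of vertices for each input vertex, reduces the evaluation of $Z_{F'}$ on simple graphs to our problem.

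The two rows give a principal $2\times2$ submatrix of $F'$ with positive entries. Its determinant is nonzero by Cauchy–Schwarz. So Theorem 1.2 applies to the nonnegative matrix $F'$. ⊣

From now on, assume that any two rows of any test matrix are dependent or orthogonal. The components of $B$ correspond under $\rho$ to those of $A$. Fix a block $B'=B_{R,C}$, which is square and nonsingular. Every argument below also applies with $R$ and $C$ exchanged.

**Claim 2.** *$B'$ is a multiple of a $\pm1$ matrix $H$ with orthogonal rows, and $w_d$ is constant on $C$ for even $d\le\Delta$.*

The test consisting of a double edge has entries $B_{a,y}^2$. Two of its rows that are nonzero in a common column are therefore proportional. By connectivity, $|B_{a,y}|=p_aq_y$ on $R\times C$, with all $p_a,q_y>0$.

The single-edge test shows that $E_0=B'B'^T$ is diagonal. Now suppose that some test has entries $B_{a,y}u(y)$ with $u>0$. Its rows are independent, so $E_1=B'\operatorname{diag}(u)^2B'^T$ is diagonal as well. Hence
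$$B'\operatorname{diag}(u)^2=E_1E_0^{-1}B'.$$
Since $B'$ has no zero entry, $u$ is constant on $C$.

An even mark $d$ at the vertex $y$ gives $u=w_d$. A pendant double edge at $y$ gives $u(y)=q_y^2\sum_ap_a^2$. So $w_d$ and $q$ are constant on $C$, and by symmetry $p$ is constant on $R$. ⊣

**Claim 3.** *After changing the signs of some basis vectors, $R$ and $C$ can be identified with $\mathbb F_2^k$ so that $B_{a,y}=\gamma(-1)^{\beta(a,y)}$, where $\beta$ is bilinear and nondegenerate. If $R=C$, the two identifications agree.*

Fix $a_0\in R$ and $y_0\in C$, equal if $R=C$. Put
$$\chi(a,y)=H_{a,y}H_{a,y_0}H_{a_0,y}H_{a_0,y_0}.$$
The rows of $\chi$ form an orthogonal basis, and each has entry $1$ at $y_0$.

Consider the test with entries $F((a,a'),y)=B_{a,y}B_{a',y}$. Up to nonzero factors, its rows include the rows of $\chi$ and their pairwise entrywise products. Such a product cannot be orthogonal to a whole basis, so it is proportional to a row of $\chi$. Comparing the entries at $y_0$ shows that it equals that row.

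Thus the rows of $\chi$ form an elementary abelian 2-group, and so do the columns. This makes $R$ and $C$ into $\mathbb F_2$-spaces, with the same structure if $R=C$. We get $\chi=(-1)^\beta$ with $\beta$ bilinear, and $\beta$ is nondegenerate because $\chi$ is nonsingular.

Finally, multiply $e_a$ by $H_{a,y_0}$ for $a\in R$, and multiply $e_y$ by $H_{a_0,y}$ for $y\in C$. If $R=C$, these prescriptions coincide and are applied once. Then $B'$ becomes a multiple of $\chi$. ⊣

The sign changes are absorbed into the $\theta_i$. Since the internal vertices of a test are even, they only change signs of rows and columns of test matrices. Our assumption on tests is therefore preserved, and we have established (F) and (E).

For (O), let $d\le\Delta$ be odd, and let $f$ be the restriction of $w_d$ to $C$. Take the test with external lists $(p,p',a)$ and $(y)$ and two internal vertices $o$ and $z$. Join $o$ to $p,p',y,z$, join $a$ to $y$, and put the mark $d$ on $z$. Both internal vertices are even.

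For values $p\in C$, $p'=0\in C$ and $a\in R$, the corresponding row is supported on $C$. Its entry at $y$ is
$$\gamma^5(-1)^{\beta(a,y)}\sum_{z\in C}f(z)\sum_{o\in R}(-1)^{\beta(o,\,p+y+z)}=\gamma^52^k(-1)^{\beta(a,y)}f(y+p).$$
As $a$ varies, $\beta(a,\cdot)$ runs through all linear functionals. So, up to a common factor, these rows are the functions of Section 6.2. They have equal norms and are pairwise dependent or orthogonal. By Lemma 6.2, $f$ is affine. ∎

### 8.4 The Algorithm Lemma

*Proof of Lemma 3.4.* **Part 1.** Isolated vertices contribute factors $\operatorname{tr}D$, so assume that $G$ is connected and has an edge. A configuration of nonzero weight lies in one component of $A$. If that component is bipartite, then $G$ must be bipartite, and there are two ways to match its sides with $R$ and $C$.

Fix the component and the matching. Summing over the fibres of $\rho^R$ and $\rho^C$ gives
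$$\gamma^{|E|}\sum_{a:V\to\mathbb F_2^k}(-1)^{\sum_{uv\in E}\beta(a_u,a_v)}\prod_{v\in V}w_{\deg v}(a_v).$$
Here each vertex uses the weight function of its side, and in the bipartite case $u$ is the endpoint on side $R$.

All the weight functions are affine. The expression is therefore a known constant times the sum of $(-1)^q$ over a possibly empty affine subspace of $\mathbb F_2^{k|V|}$, where $q$ has degree at most two. After parametrising the subspace, we need only count the zeros of a quadratic polynomial over $\mathbb F_2$. This takes polynomial time ([11]; [18, Theorems 6.30 and 6.32]).

**Part 2.** For each block, first check that it has no zero entry. Choose $i_0\in R$ and $j_0\in C$, equal if $R=C$, and put
$$\gamma=A_{i_0,j_0},\qquad\theta_i=A_{i,j_0}/\gamma,\qquad\theta_j=A_{i_0,j}/\gamma,\qquad\chi_{i,j}=\frac{A_{i,j}}{\gamma\theta_i\theta_j}\qquad(i\in R,\ j\in C).$$
Check that $\chi$ is a $\pm1$ matrix and that its set of rows and its set of columns are each closed under entrywise multiplication. If so, (F) holds, with $\rho^R(i)$ the $i$th row and $\rho^C(j)$ the $j$th column of $\chi$.

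Conversely, suppose that (F) holds with some data, which we distinguish by tildes. Then
$$\chi_{i,j}=(-1)^{\tilde\beta(\tilde\rho^R(i)+\tilde\rho^R(i_0),\ \tilde\rho^C(j)+\tilde\rho^C(j_0))},$$
so the checks succeed. Moreover, $\rho^R$ and $\tilde\rho^R$ differ by an affine bijection, and
$$\theta_i=\tilde\theta_{i_0}^{-1}\tilde\theta_i\,(-1)^{\tilde\beta(\tilde\rho^R(i)+\tilde\rho^R(i_0),\ \tilde\rho^C(j_0))}\qquad(i\in R).$$
The same holds for $C$. Thus $w_d$ and $\tilde w_d$ differ by an affine change of variable, a nonzero factor and, for odd $d$, a character. None of these changes affects (E) or (O).

By Lemma 6.2, a function $f$ is affine exactly when
$$\langle f,f_{p,a}\rangle^3-\|f\|^4\langle f,f_{p,a}\rangle=0\qquad\text{for all }p,a.$$
For $f=w_{2j+1}$, each left side has the form $\sum_b\eta_bb^j$ with at most $m^6$ distinct positive bases. If it vanishes for $0\le j<m^6$, it vanishes for every $j$. Similarly, $w_{2j}(a)-w_{2j}(a')$ has at most $m$ bases, so it vanishes for every $j$ if it vanishes for $1\le j\le m$.

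It therefore suffices to check (E) and (O) for $d\le\min(\Delta,2m^6)$. Since $2^k\le m$, these checks take polynomial time. ∎
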